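\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}

\begin{document}
\title[The critical H\"older exponent]{The critical H\"older exponent for generic regularity in the obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that generic regularity of the free boundary in the obstacle problem in $\R^n$ depends on the H\"older exponent $\alpha$ of the right-hand side, with threshold $1-2/n$. Below this value there is an open set of data for which every solution has a singular point. Above it, singular points are absent for generic boundary values, also for operators with Lipschitz coefficients. The second result rests on a quasi-monotonicity formula for the difference of two solutions.
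\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the stability of singular free boundary points in obstacle problems with H\"older continuous data. Once the obstacle has been subtracted, the equilibrium of a constrained membrane solves
\begin{equation}\label{e:obst}
\dv(A\nabla u)=f\chi_{\{u>0\}},\quad u\ge0\quad\text{in }\Omega,\qquad u=g\quad\text{on }\de\Omega,
\end{equation}
with $f>0$; see \cite{PSU} for background. The free boundary splits into a $C^1$ hypersurface $\Reg(u)$ and a closed set $\Sing(u)$, at whose points $\{u=0\}$ has density zero. This theory is due to Caffarelli \cite{Ca77,Ca98}, and was later approached through monotonicity formulas by Weiss \cite{Weiss} and Monneau \cite{Mo}. Focardi, Gelli and Spadaro \cite{FGS} proved that it holds whenever $A$ is Lipschitz and $f$ is H\"older continuous.

Singular points do occur \cite{Sch77}, but Schaeffer \cite{Sch74} conjectured that they are absent for generic data. It is natural to ask whether this holds in the same generality as the structure theory. We show that it does not, and we find the exponent at which the answer changes. The next statement collects Theorems~\ref{t:generic} and~\ref{t:stable}.

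\begin{theorem}\label{t:main}
Let $\Omega\subset\R^n$, $n\ge2$, be smooth, bounded and open, and let $\alpha\in(0,1]$.
\begin{itemize}
\item[(i)] Suppose $\alpha<1-\frac2n$ and $A\equiv I$. There is a nonempty open set of pairs of positive functions $(f,g)\in C^{0,\alpha}(\overline\Omega)\times C^0(\de\Omega)$ for which the solution of \eqref{e:obst} has a singular point.
\item[(ii)] Suppose $\alpha>1-\frac2n$. Fix a Lipschitz, symmetric, uniformly elliptic $A$ and a positive $f\in C^{0,\alpha}(\overline\Omega)$. The data $g$ for which $\Sing(u)=\emptyset$ form an open and dense subset of the positive functions in $C^0(\de\Omega)$, and also of those in $C^\infty(\de\Omega)$.
\end{itemize}
\end{theorem}

Thus Schaeffer's conjecture is false for $C^{2,\alpha}$ obstacles when $\alpha<1-2/n$, even if the obstacle and the boundary values may both be perturbed. We know of no earlier example of stable singularities for \eqref{e:obst}. The endpoint $\alpha=1-2/n$ is not decided here.

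Generic regularity was proved in the plane by Monneau \cite{Mo}. For the Laplacian with constant $f$, Figalli, Ros-Oton and Serra \cite{FRS} proved that generically $\cH^{n-4}(\Sing(u))=0$, which settles $n\le4$, and Kim \cite{Kim} recently settled $n=5$. Franceschini and Zato\'n \cite{FZ} studied the singular set and its instability for $f\in C^\infty$. These works treat monotone one-parameter families, and for $n\ge3$ they use expansions of an order that H\"older data do not allow. Part (ii) covers smooth data in all dimensions as a special case. It uses several parameters, however, and makes no claim about a prescribed monotone family.

The exponent has a simple origin. Near the most degenerate singular points, $\{u=0\}$ is a thin layer whose thickness behaves like a $C^{1,\alpha}$ function of $n-1$ variables. A change of $g$ roughly adds an affine function to it, and a singular point appears where the value and the gradient of the sum vanish. A cell of side $r$ accounts for a set of affine functions of measure $r^{1+\alpha}r^{(n-1)\alpha}$, and there are $r^{1-n}$ cells. One therefore compares $1+n\alpha$ with $n-1$.

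To make this count rigorous in (ii), we follow the idea of \cite{FGS}: once the coefficients are normalized at the base point, a monotonicity formula for the Laplacian survives up to errors that are integrable across scales. Monneau's formula compares a solution with a polynomial. Ours compares it with a second solution, and contains an additional negative term of finite rank. It shows that certain changes of $g$ remain visible at all scales. We also use the formulas of \cite{FGS} directly, together with the second blow-up of Figalli and Serra \cite{FS}, the frequency gap of Franceschini and Savin \cite{FrS}, Gaussian weights as in Poon \cite{Poon}, derivatives of the solution map in the spirit of Mignot \cite{Mi}, and the duality proof of Runge's theorem \cite{Lax}. The construction for (i) is modelled on the counterexamples of Whitney \cite{Wh} and Buczolich \cite{Bu} to Sard-type statements. Its robustness comes from a covering property like that of the blenders of Bonatti and D\'iaz \cite{BD}.

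Section~\ref{s:prel} fixes the notation and states the results we borrow. The quasi-monotonicity formula is proved in Section~\ref{s:mono} (Theorem~\ref{t:mono}), and is applied in Section~\ref{s:generic} to prove (ii). Section~\ref{s:stable}, which is independent of those two sections, contains the proof of (i).

\section{Preliminaries}\label{s:prel}

We assume throughout that
\begin{itemize}
\item[(H1)] $A$ is Lipschitz, symmetric and uniformly elliptic on $\overline\Omega$;
\item[(H2)] $f\in C^{0,\alpha}(\overline\Omega)$ is positive, with $0<\alpha<1$;
\item[(H3)] $g\in C^0(\de\Omega)$ is positive.
\end{itemize}
The case $\alpha=1$ of Theorem~\ref{t:main} follows by lowering $\alpha$. We write $\cL=\dv(A\nabla\,\cdot\,)$, $x=(x',x_n)$ and $H=\{x_n=0\}$. Balls in $H\simeq\R^{n-1}$ are denoted by $B'_r$.

Problem \eqref{e:obst} has a unique solution $u=u_g$, continuous on $\overline\Omega$ and in $W^{2,q}_{\rm loc}$ for all $q<\infty$. We set $\Lambda_u=\{u=0\}$, a compact subset of $\Omega$, and $N_u=\Omega\setminus\Lambda_u$. The solution is the least $v\ge0$ with $\cL v\le f$ in $\Omega$ and $v\ge g$ on $\de\Omega$. Hence $g\mapsto u_g(x)$ is nondecreasing and convex. If $u'$ has data $(f',g')$, Kato's inequality and the maximum principle give
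\begin{equation}\label{e:kato}
\cL(u-u')^\pm\ge-|f-f'|,\qquad \|u-u'\|_\infty\le\|g-g'\|_\infty+C\|f-f'\|_\infty .
\end{equation}
The usual quadratic barrier gives nondegeneracy: if $U\subset N_u$ is open, $y\in U$, $B_s(y)\Subset\Omega$ and $u=0$ on $\de U\cap B_s(y)$, then
\begin{equation}\label{e:nondeg}
\sup_Uu\ge cs^2 .
\end{equation}

An affine change of variables reduces any free boundary point to the origin, with $A(0)=I$ and $f(0)=1$. We then put $u_r=r^{-2}u(r\,\cdot)$. Let $\mathcal P$ be the set of nonnegative quadratic forms with Laplacian $1$.

\begin{theorem}[{\cite[Proposition 3.2, Theorems 3.7 and 3.8, Section 4]{FGS}}]\label{t:FGS}
With this normalization the following hold.
\begin{itemize}
\item[(a)] As $r\downarrow0$, $u_r$ is bounded in $W^{2,q}(B_R)$ for all $q,R<\infty$.
\item[(b)] Either every limit of $u_r$ is a half-space solution, and the point is regular, or $u_r\to p\in\mathcal P$ in $C^1_{\rm loc}$, and the point is singular.
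\item[(c)] At a singular point, $\int_{\de B_1}(u_r-p')^2+Cr^\alpha$ is nondecreasing for small $r$, for each $p'\in\mathcal P$.
\item[(d)] For Weiss' energy $\Phi$, the function $e^{Cr}\Phi(r)+Cr^\alpha$ is nondecreasing, with $C$ locally uniform in the point and the data. Its limit at $0$ is a dimensional constant $\vartheta>0$ at regular points, and $2\vartheta$ at singular points.
\end{itemize}
\end{theorem}

If $g_j\to g$ uniformly, then $u_{g_j}\to u_g$ in $C^1_{\rm loc}$. By \eqref{e:nondeg} and (d), singular points of $u_{g_j}$ accumulate only at singular points of $u_g$. This proves the openness in Theorem~\ref{t:main}(ii).

We also need a Liouville theorem for the thin obstacle problem.

\begin{lemma}\label{l:liouville}
Let $q\in H^1_{\rm loc}(\R^n)$ be superharmonic, harmonic off $H$ and nonnegative on $H$. Suppose that $\int\nabla q\cdot\nabla(q\psi)\le0$ for all $0\le\psi\in C^\infty_c$, and that
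\[
\|q(R\,\cdot)\|_{L^2(\de B_1)}\le\max\{R^2,R^{2+\alpha}\}\quad\text{for all }R>0 .
\]
Then $q$ is a harmonic quadratic form.
\end{lemma}

\begin{proof}
The part of $q$ that is odd in $x_n$ is entire harmonic, hence a quadratic form. The even part solves the thin obstacle problem; suppose it is nonzero. Its Almgren frequency is nondecreasing, is constant only for homogeneous solutions, and tends at infinity to the degree of a nonzero homogeneous solution (see \cite[Chapter~9]{PSU}). The growth bound places the frequency in $[2,2+\alpha]$. No nonzero homogeneous solution has degree in $(2,3)$, by \cite[Theorem~1]{FrS}. So the even part is $2$-homogeneous, and such solutions are harmonic polynomials \cite[Lemma~1.3.4]{GP}.
\end{proof}

\section{A quasi-monotonicity formula for pairs of solutions}\label{s:mono}

In this section we bound from below the decay of the difference of two solutions, assuming that both coincidence sets lie near a hyperplane or near a subspace of codimension two.

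\subsection{Notation and preliminary results}

\begin{definition}
Let $O$ be open, $S$ closed, and $w\in H^1_{\rm loc}(O)$ with $\cL w=0$ in $O\setminus S$. We call $w$ \emph{$S$-admissible} if $\cL w^\pm\ge0$ in $O$. We call it \emph{$S$-harmonic} if $\psi w\in H^1_0(O\setminus S)$ for all $\psi\in C_c^\infty(O)$.
\end{definition}

By \eqref{e:kato}, $u_g-u_{g'}$ is $(\Lambda_{u_g}\cup\Lambda_{u_{g'}})$-admissible. An $S$-harmonic function is $S$-admissible, as one sees by testing with $\psi\min\{w^\pm/t,1\}$ and letting $t\downarrow0$. If $w$ is $S$-admissible, then $\cL w$ is a measure carried by $S$, and
\begin{equation}\label{e:adm}
|\cL w|\le\cL|w|,\qquad \int A\nabla w\cdot\nabla(w\psi)\le0\quad\text{for }0\le\psi\in C_c^\infty(O).
\end{equation}
In particular $w$ satisfies Caccioppoli's inequality.

Let $G$ be the standard Gaussian density. In this section $(\phi,\psi)=\int\phi\psi\,G\,dy$, and $\|\cdot\|$ is the corresponding norm. We put
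\[
\|\phi\|_1^2=\|\phi\|^2+\|\nabla\phi\|^2,\qquad \cB_k(\phi,\psi)=(\nabla\phi,\nabla\psi)-k(\phi,\psi).
\]
We shall use the spaces
\[
Y_1=\operatorname{span}\{y_n,|y_n|\},\qquad Y_2=Y_1+y_1Y_1+\dots+y_{n-1}Y_1,
\]
of dimensions $2$ and $2n$. Their elements vanish on $H$ and are harmonic off $H$.

\begin{lemma}\label{l:algebra}
For $k=1,2$ there is a finite set $\mathcal E_k$ of locally Lipschitz functions $E$, with $|E|\le C|y_n|(1+|y|)$ and $|\nabla E|\le C(1+|y|)$, such that the forms
\[
Q_k(\phi)=\|\phi\|^2-\sum_{E\in\mathcal E_k}(\phi,E)^2,\qquad
\cD_k(\phi)=\cB_k(\phi,\phi)-\sum_{E\in\mathcal E_k}(\phi,E)\,\cB_k(\phi,E)
\]
have the following properties: $Q_k$ is negative definite on $Y_k$, and
\begin{equation}\label{e:diss}
\cD_k(\phi)\ge c\sum_{E\in\mathcal E_k}\cB_k(\phi,E)^2\qquad\text{whenever }\|\phi\|_1<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Expand $\phi$ in Hermite polynomials of $y'$, and split each coefficient into its even and odd parts in $t=y_n$. The resulting blocks are orthogonal for $(\cdot,\cdot)$ and for $\cB_k$. On a block of tangential degree $l$, $\cB_k$ reduces to
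\[
b_j(\phi,\psi)=(\phi',\psi')-j(\phi,\psi),\qquad j=k-l .
\]
The Hermite polynomial of degree $i$ is an eigenfunction of $b_j$ with eigenvalue $i-j$.

If $j\le0$, then $b_j\ge0$ and the block is orthogonal to $Y_k$, so no function $E$ is needed. In each remaining block we choose one function $E(t)$, to be multiplied by the tangential factor $1$ or $y_i$. We need
\[
d(\phi):=b_j(\phi,\phi)-(\phi,E)\,b_j(\phi,E)\ge c\,b_j(\phi,E)^2,
\]
and we need $(t,E)^2>1$ in odd blocks and $(|t|,E)^2>1$ in even blocks. Put $\kappa=(|t|,1)=\sqrt{2/\pi}$. Integration by parts gives $b_1(|t|,\psi)=-\kappa\psi(0)$.

\emph{Odd blocks.} Take $E=\sqrt2\,t$. For $\phi=at+\psi$ with $\psi\perp t$, we have $d(\phi)=(j-1)a^2+b_j(\psi,\psi)$, where $b_j(\psi,\psi)\ge0$. Also $b_j(\phi,t)=(1-j)a$. Both requirements follow.

\emph{Even blocks with $j=1$.} Take $E=\sqrt2\,|t|$ and write $\phi=a|t|+\psi$ with $\psi\perp|t|$. Then $d(\phi)=b_1(\psi,\psi)$ and $b_1(\phi,E)=b_1(\psi,E)$. Let $\psi_0$ be the mean of $\psi$. Orthogonality gives $\kappa\psi_0=-(\psi-\psi_0,|t|-\kappa)$, so $\psi_0^2\le(\frac\pi2-1)\|\psi-\psi_0\|^2$. Since $\psi$ is even,
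\[
\|\psi\|^2\le\tfrac\pi2\|\psi-\psi_0\|^2\le\tfrac\pi4\|\psi'\|^2 .
\]
Hence $d(\phi)\ge c\|\psi\|_1^2$, which suffices.

\emph{The even block with $j=2$.} Take $E=\sqrt\beta\,E_*$, where $E_*=|t|-\frac\kappa2t^2$ and $\beta>0$ will be chosen. We have $E_*=\frac\kappa2+R$, where $R=|t|-\kappa-\frac\kappa2(t^2-1)$ is orthogonal to $1$ and $t^2$, and
\[
\|R\|^2=1-\tfrac3\pi,\qquad b_2(R,R)=\tfrac4\pi-1 .
\]
Neither $d(\phi)$ nor $b_2(\phi,E)$ depends on the component of $\phi$ along $t^2-1$. We may thus write $\phi=s/\sqrt2+\psi$, with $s\in\R$ and $\psi$ even and orthogonal to $1$ and $t^2$. Such $\psi$ form a Hilbert space with norm $|\psi|^2=b_2(\psi,\psi)\ge2\|\psi\|^2$. Then
\[
b_2(\phi,\phi)=|\psi|^2-s^2,\quad (\phi,E_*)=c_1\big(s+l_1(\psi)\big),\quad -b_2(\phi,E_*)=c_2\big(s+l_2(\psi)\big),
\]
where $c_1=\kappa/\sqrt8$, $c_2=\kappa/\sqrt2$, and the functionals $l_i$ satisfy
\[
|l_1|^2\le2\pi-6<1,\qquad |l_2|^2=4-\pi<1 .
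\]
So $(\cdot,E_*)$ and $-b_2(\cdot,E_*)$ are timelike covectors of the Lorentzian form $b_2$, lying in the same cone. Choose the time axis along the sum of their normalizations. In the new Lorentz coordinates the same formulas hold, with new constants $c_i>0$ and with $l_1=-l_2=l$, $|l|<1$. With $m=\beta c_1c_2$ we obtain
\[
d(\phi)=(m-1)s^2+|\psi|^2-m\,l(\psi)^2 .
\]
Choose $\beta$ so that $1<m<|l|^{-2}$. Then $d$ is coercive modulo $t^2-1$, which gives the first requirement. Since $E(0)=0$, we have $b_2(|t|,E)=-(|t|,E)$. Hence $0<d(|t|)=(|t|,E)^2-1$, which is the second.
\end{proof}

The definition of $\cD_k$ and \eqref{e:diss} imply
\begin{equation}\label{e:diss2}
\cB_k(\phi,\phi)\ge-C\|\phi\|\,\cD_k(\phi)^{1/2},\qquad \|\phi\|_1^2\le C\big(\cD_k(\phi)+\|\phi\|^2\big).
\end{equation}

\subsection{The formula}
Fix a cut-off function $\zeta\in C_c^\infty(B_{3/2})$, $0\le\zeta\le1$, equal to $1$ on $B_1$. For $T\in(0,1]$ and $w\in L^2(B_{2T})$ set
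\[
w_\rho(y)=\rho^{-k}\zeta(\rho y/T)\,w(\rho y),\qquad
\cM_k^T(\rho,w)=Q_k(w_\rho)+\rho^{\alpha/4}\|w_\rho\|^2+\rho\int_{B_{2T}}w^2 .
\]
For fixed $\rho$, this is a continuous quadratic form on $L^2(B_{2T})$.

\begin{theorem}\label{t:mono}
Let $k\in\{1,2\}$ and $r\ge0$, and let $w\in L^2(B_{2T})$ be $S$-admissible in $B_{2T}$. Suppose that in $B_{2T}$
\begin{equation}\label{e:hyp}
|A(x)-I|\le|x|/4,\qquad S\subset\big\{|x_n|\le(|x|+r)^{1+\alpha/2}\big\}.
\end{equation}
There is $\rho_*(n,\alpha,T)>0$ such that $\cM^T_k(\rho,w)$ is nondecreasing for $\rho\in[r,\rho_*]$, $\rho>0$.
\end{theorem}

\begin{proof}
Write $\phi=w_\rho$, so that $\rho\,\de_\rho\phi=y\cdot\nabla\phi-k\phi$. As $\nabla G=-yG$,
\begin{equation}\label{e:evol}
(\rho\,\de_\rho\phi,\psi)=\cB_k(\phi,\psi)-\mathcal I(\psi),\qquad \mathcal I(\psi):=\int\nabla\phi\cdot\nabla(\psi G)\,dy .
\end{equation}
We estimate $\mathcal I(\phi)$ and $\mathcal I(E)$ by inserting the matrix $A(\rho y)$.

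Let $\rho\le T^2$ and $a=\|w\|_{L^2(B_{2T})}$, and let $\mathcal R$ denote any quantity of the form $C\rho^{-C}e^{-1/(2\rho)}$. The region $|y|\ge\rho^{-1/2}$ contains all terms in which the cut-off is differentiated. By Caccioppoli's inequality, it contributes at most $\mathcal Ra^2$ to integrals that are quadratic in $w$, and at most $\mathcal Ra$ to linear ones. On the complementary region, $|A(\rho y)-I|\le\rho^{\alpha/2}$. The second inequality in \eqref{e:adm} and the Gaussian inequality $\||y|\phi\|\le C\|\phi\|_1$ therefore give
\[
\mathcal I(\phi)\le C\rho^{\alpha/2}\|\phi\|_1^2+\mathcal Ra^2 .
\]

For $\rho\ge r$ and $y\in S/\rho$, \eqref{e:hyp} gives $|E(y)|\le C\rho^{\alpha/2}\Psi(y)$, where $\Psi=(1+|y|^2)^2$. By the first inequality in \eqref{e:adm}, the rescaled measure $\cL w$ tested with $EG$ times the cut-off is bounded by $C\rho^{\alpha/2}$ times the rescaled measure $\cL|w|$ tested with $\Psi G$ times the cut-off. After an integration by parts, the latter pairing is at most $C\|\nabla\phi\|+\mathcal Ra$. Hence
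\[
|\mathcal I(E)|\le C\rho^{\alpha/2}\|\phi\|_1+\mathcal Ra .
\]

Now use \eqref{e:evol} with $\psi=\phi$ and with $\psi=E$. Since $|(\phi,E)|\le C\|\phi\|\le C\rho^{-C}a$,
\[
\tfrac\rho2\,\de_\rho\cM_k^T\ge\cD_k(\phi)+\rho^{\alpha/4}\cB_k(\phi,\phi)+\tfrac\alpha8\rho^{\alpha/4}\|\phi\|^2-C\rho^{\alpha/2}\|\phi\|_1^2+\big(\tfrac\rho2-\mathcal R\big)a^2 .
\]
By \eqref{e:diss2} and Young's inequality, for small $\rho$ the right-hand side is at least
\[
\tfrac12\cD_k(\phi)+\big(\tfrac\alpha8\rho^{\alpha/4}-C\rho^{\alpha/2}\big)\|\phi\|^2\ge0 .\qedhere
\]
\end{proof}

\subsection{Codimension two}
When $S$ has small capacity, compactness is enough. Let $\Pi$ be the orthogonal projection of $L^2(B_1)$ onto the affine functions, and let $\epsilon_n=1/(2n)$. Norms in the next lemma are those of $L^2(B_1)$.

\begin{lemma}\label{l:cone}
There is $\delta_0(n)>0$ with the following property. Let $w\in L^2(B_1)$ be $S$-admissible in $B_1$. Suppose that $|A-I|\le\delta_0$, and that $S\cap B_1$ lies within distance $\delta_0$ of the union of two subspaces of codimension two. If $\|w-\Pi w\|\le\|\Pi w\|$, then $\tilde w=w(\cdot/2)$ satisfies
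\[
\|\tilde w-\Pi\tilde w\|\le\tfrac34\|\Pi\tilde w\|,\qquad\|\Pi\tilde w\|\ge2^{-1-\epsilon_n}\|\Pi w\| .
\]
\end{lemma}

\begin{proof}
Take counterexamples with $\delta_0\to0$ and $\|\Pi w\|=1$. By Caccioppoli's inequality, a subsequence converges weakly in $L^2(B_1)$ and in $H^1_{\rm loc}$, and strongly in $L^2(B_{1/2})$. The limit $w$ is harmonic off a set of zero capacity, hence harmonic, and $\|w-\Pi w\|\le1=\|\Pi w\|$. Expanding it in homogeneous harmonic polynomials gives $\|\tilde w-\Pi\tilde w\|\le\frac14$ and $\|\Pi\tilde w\|\ge\frac12$. Both conclusions thus hold strictly in the limit, a contradiction.
\end{proof}

\section{Generic regularity of the free boundary}\label{s:generic}

Here $A$ and $f$ are fixed. Given $g$, choose functions $\eta_i\in C^\infty(\de\Omega)$ whose span is dense in $C^0(\de\Omega)$, such that $\eta_1$ is a nonzero constant and $\sum\|\eta_i\|_\infty<\min g$. Equip $\Xi=[-1,1]^{\mathbb N}$ with the product of the normalized Lebesgue measures. For $\xi\in\Xi$, let $u_\xi$ be the solution with boundary values $g+\sum\xi_i\eta_i$.

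\begin{theorem}\label{t:generic}
If $\alpha>1-2/n$, then $\Sing(u_\xi)=\emptyset$ for almost every $\xi\in\Xi$.
\end{theorem}

Since $\sum\|\eta_i\|_{C^i}$ may be taken arbitrarily small, this gives the density in Theorem~\ref{t:main}(ii).

\subsection{Blow-ups of rank one}
The argument below adapts that of \cite{FS}, with the Monneau formula of \cite{FGS} in place of the exact one.

\begin{proposition}\label{p:expansion}
If the blow-up $p$ of $u$ at a singular point $x_0$ has rank one, then $u(x_0+y)=p(y)+O(|y|^{2+\alpha})$.
\end{proposition}

\begin{proof}
Normalize so that $x_0=0$ and $p=\frac12x_n^2$. By Theorem~\ref{t:FGS}(a),
\[
\Delta(u_r-p)=-\chi_{\{u_r=0\}}+F_r,\qquad\|F_r\|_{L^q(B_R)}\le C_{q,R}\,r^\alpha .
\]
As $u_r-p\le0$ on $\{u_r=0\}$, we have $\Delta|u_r-p|\ge-|F_r|$. By the local maximum principle it suffices to prove that $h(r):=\|u_r-p\|_{L^2(\de B_1)}$ is $O(r^\alpha)$. We know that $h(0^+)=0$.

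Suppose that $h(r)r^{-\alpha}$ is unbounded. Let $s_j$ maximize it on $[1/j,r_0]$, and let $r_j$ maximize $h$ on $(0,s_j]$. With $h_j=h(r_j)$, we have $r_j\to0$, $r_j^\alpha=o(h_j)$, and
\[
h(r)\le h_j\max\{1,(r/r_j)^\alpha\}\quad\text{for }r\le r_0 .
\]
The functions $q_j=(u_{r_j}-p)/h_j$ satisfy $\Delta q_j\le o(1)$ and $q_j\Delta q_j\ge-o(1)|q_j|$, where $o(1)\to0$ in $L^2_{\rm loc}$. They are therefore bounded in $H^1_{\rm loc}$. They are nonnegative on $H$, and the sets $\{u_{r_j}=0\}$ shrink locally to $H$. By lower semicontinuity and compactness of traces, a weak limit $q$ satisfies the assumptions of Lemma~\ref{l:liouville}, and $\|q\|_{L^2(\de B_1)}=1$. So $q$ is a nonzero harmonic quadratic form with $q\ge0$ on $H$.

For $|e|=1$, apply Theorem~\ref{t:FGS}(c) with $p'=\frac12(e\cdot x)^2$:
\[
\int_{\de B_1}(p-p')^2\le\int_{\de B_1}(p-p'+h_jq_j)^2+Cr_j^\alpha .
\]
Dividing by $h_j$ and passing to the limit gives $\int_{\de B_1}q\,(p-p')\ge0$, that is, $q(e)\le q(e_n)$. But $q(e_n)=-\sum_{i<n}q(e_i)\le0$. Hence $q\le0$, which is impossible for a nonzero harmonic quadratic form.
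\end{proof}

\subsection{Variations of the boundary values}
Let $u=u_g$. For $\eta\in C^\infty(\de\Omega)$, let $J\eta$ be the $\Lambda_u$-harmonic function in $\Omega$ with boundary values $\eta$. It depends linearly on $\eta$, and $|J\eta|\le\|\eta\|_\infty$. We call $g$ \emph{good} if the convex function $t\mapsto\int_\Omega u_{g+t}$ is differentiable at $0$. On each line in the direction $\eta_1$, all but countably many data are good. So almost every $\xi\in\Xi$ gives a good datum, and we call such $\xi$ good too.

\begin{lemma}\label{l:diff}
Let $g$ be good. Suppose that $g_j,g_j'\to g$ and $(g_j-g_j')/\tau_j\to\eta\in C^\infty(\de\Omega)$ uniformly, where $\tau_j\downarrow0$. Then $w_j=(u_{g_j}-u_{g'_j})/\tau_j$ converges to $J\eta$ in $L^2(\Omega)$.
\end{lemma}

\begin{proof}
We may assume $|g_j-g_j'|\le\tau_j$. The $w_j$ are admissible and bounded, hence bounded in $H^1_{\rm loc}$. For large $j$ they solve $\cL w_j=0$ near $\de\Omega$ and on any given compact subset of $N_u$. So any limit $w$ solves $\cL w=0$ in $N_u$ and equals $\eta$ on $\de\Omega$. It remains to show that $\psi w\in H^1_0(N_u)$ for $0\le\psi\in C_c^\infty(\Omega)$.

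By monotonicity and convexity, for $t\ge\tau_j$,
\[
w_j\le\frac{u_{g_j'+t}-u_{g_j'}}t,\qquad -w_j\le\frac{u_{g_j+t}-u_{g_j}}t .
\]
Hence $|w|\le h:=\lim_{t\downarrow0}(u_{g+t}-u_g)/t$. Since $g$ is good, $h$ is also the almost everywhere limit of $(u_g-u_{g-t})/t$. These quotients are continuous, vanish on $\Lambda_u$, and are bounded in $H^1_{\rm loc}$. Thus $\psi h\in H^1_0(N_u)$, and $|\psi w|\le\psi h$ gives the claim.
\end{proof}

\begin{lemma}\label{l:runge}
Every neighbourhood $O\subset\Omega$ of a point $x_0\in\Lambda_u$ contains a ball $B=B_t(x_0)$ with the following property: each $\Lambda_u$-harmonic function in $O$ is a limit in $L^2(B)$ of functions $J\eta$, with $\eta\in\operatorname{span}\{\eta_i\}$.
\end{lemma}

\begin{proof}
Fix $s>0$ with $B_{3s}(x_0)\Subset O$, and let $t<s$. Consider a component $U$ of $N_u\setminus\overline B$ whose closure does not meet $\de\Omega$. Then $\de U\subset\Lambda_u\cup\de B$. By the maximum principle, $\de U$ meets $\de B$ and $\sup_Uu\le\sup_Bu$. If $t$ is small, \eqref{e:nondeg} shows that $U$ contains no point of $\de B_{2s}(x_0)$. So $U\subset B_{2s}(x_0)$.

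Let $F\in L^2(B)$ be orthogonal to all $J\eta_i$, and let $v\in H^1_0(N_u)$ solve $-\cL v=F$ in $N_u$. By Green's formula and the density of the span of the $\eta_i$, the conormal derivative of $v$ vanishes on $\de\Omega$. Hence $v$, extended by zero, solves the equation across $\de\Omega$. Operators with Lipschitz coefficients have the unique continuation property \cite{AKS}, so $v=0$ on all components of $N_u\setminus\overline B$ that reach $\de\Omega$. Therefore $v$ has compact support in $O$.

If $w$ is $\Lambda_u$-harmonic in $O$, we may now test each of the two equations with the other solution. This gives $\int Fw=\int A\nabla v\cdot\nabla w=0$, and the Hahn--Banach theorem concludes the proof.
\end{proof}

For a finitely supported sequence $\xi$, we write $J\xi=J(\sum\xi_i\eta_i)$. By Fubini's theorem, a compact subset of $\Xi$ is null if, for some finite-dimensional space $X$ of such sequences, it meets every translate of $X$ in a Lebesgue null set.

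\subsection{The top stratum}
Let $\mathcal F_m$ be the compact set of triples $(\xi,x,e)\in\Xi\times\Omega\times\R^n$ such that $\dist(x,\de\Omega)\ge2/m$, $A(x)e\cdot e=f(x)$, and
\[
\big|u_\xi(x+y)-\tfrac12(e\cdot y)^2\big|\le m|y|^{2+\alpha}\quad\text{for }|y|\le1/m .
\]

\begin{proposition}\label{p:top}
Let $\alpha>1-2/n$. Every $(\xi^0,x^0,e^0)\in\mathcal F_m$ with $\xi^0$ good has a compact neighbourhood $\mathcal N$ in $\mathcal F_m$ whose projection to $\Xi$ is null.
\end{proposition}

\begin{proof}
\emph{Step 1: close triples.} Call two triples $r$-close if
\[
|x-x'|\le r,\qquad|e-e'|\le r^\alpha,\qquad|e\cdot(x-x')|\le r^{1+\alpha}.
\]
In this proof primes label the second triple. The set $\mathcal F_m$ is a union of at most $Cr^{-n-n\alpha}$ compact sets, in each of which any two triples are $r$-close. Indeed, confine $e/|e|$ to one of $Cr^{-(n-1)\alpha}$ caps of radius $cr^\alpha$. Then confine $x$ to one of $Cr^{-n-\alpha}$ boxes, with side $cr^{1+\alpha}$ along the centre of the cap and sides $cr$ in the orthogonal directions. The length $|e|$ is a Lipschitz function of $e/|e|$ and an $\alpha$-H\"older function of $x$.

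For $r$-close triples, $r$ small and $|y|\le1/(2m)$, the definition of $\mathcal F_m$ gives
\begin{equation}\label{e:close}
|u_\xi-u_{\xi'}|(x+y)\le C(|y|+r)^{2+\alpha}.
\end{equation}
It also gives $|e\cdot y|\le C(|y|+r)^{1+\alpha/2}$ whenever one of the two solutions vanishes at $x+y$.

To $(x,e)$ we attach the coordinates $y\mapsto x+\lambda A^{1/2}(x)Oy$. Here $O$ is a rotation, continuous in $(x,e)$ near $(x^0,e^0)$, such that $H$ corresponds to $x+e^\perp$. If $\lambda$ is small, then in these coordinates \eqref{e:hyp} holds in $B_2$, with $S=\Lambda_{u_\xi}\cup\Lambda_{u_{\xi'}}$ and with $r/\lambda$ in place of $r$. Moreover $A\to I$ on $B_2$ as $\lambda\to0$.

\emph{Step 2: directions in which $\cM_k$ is negative.} We work in the coordinates of $(x^0,e^0)$, and $\Lambda$ and $J$ refer to $u_{\xi^0}$. For $D\in Y_k$ and $\rho\le1$, the function $\rho^{-k}D(\rho\,\cdot)$ lies in $Y_k$ and has Gaussian norm at least $\|D\|$. By Lemma~\ref{l:algebra} we can fix $c>0$ and a small $\rho_1\le\rho_*(n,\alpha,1)$ such that
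\[
\cM^1_k(\rho_1,D)\le-3c\|D\|^2\qquad\text{for }D\in Y_k,\ k=1,2 .
\]

For small $s>0$, put $S_s=(\Lambda\cap\overline B_s)\cup(H\setminus B_s)$. Let $\chi$ be a standard cut-off that vanishes on $B_{2s}$ and equals $1$ outside $B_{3s}$. For $D\in Y_2$, let $w^D$ be the $S_s$-harmonic function in $B_2$ with $z:=w^D-\chi D\in H^1_0(B_2\setminus S_s)$. Then
\[
\int A\nabla z\cdot\nabla z=-\int\big(A\nabla(\chi D)-\nabla D\big)\cdot\nabla z-\int\nabla D\cdot\nabla z .
\]
Since $z=0$ on $H\setminus B_s$, the last integral is at most $C\|D\|\int_{H\cap B_s}|z|$ in absolute value. It follows that $w^D\to D$ in $H^1(B_2)$ as $\lambda,s\to0$. Fix $\lambda$ and $s$ so that $\cM_k^1(\rho_1,w^D)\le-2c\|D\|^2$ on $Y_k$. By Theorem~\ref{t:mono} with $r=0$, the same bound holds for every $\rho\le\rho_1$.

In $B_s$ the functions $w^D$ are $\Lambda$-harmonic. By Lemma~\ref{l:runge} there is $T$ such that they are limits in $L^2(B_{2T})$ of functions $J\xi$. Replacing the cut-off radius $1$ by $T$ increases $\cM_k(\rho,w^D)$ by at most $o(1)\|D\|^2$ as $\rho\to0$. So we can fix $\rho_0\le\rho_*(n,\alpha,T)$ with $\cM_k^T(\rho_0,w^D)\le-c\|D\|^2$ on $Y_k$.

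Approximate $w^D$ for $D$ in a basis of $Y_2$ that extends a basis of $Y_1$. We obtain spaces $X_1\subset X_2$ of finitely supported sequences, of dimensions $2$ and $2n$, such that $\xi\mapsto\cM^T_k(\rho_0,J\xi)$ is negative definite on $X_k$.

\emph{Step 3: separation of parameters.} By Lemma~\ref{l:diff} and the compactness of the unit sphere of $X_k$, there are a compact neighbourhood $\mathcal N$ and $c'>0$ with the following property. For two triples in $\mathcal N$ with $0\ne\xi-\xi'\in X_k$, the function $w=(u_\xi-u_{\xi'})/|\xi-\xi'|$, read in the coordinates of $(x,e)$, satisfies $\cM_k^T(\rho_0,w)\le-c'$.

Suppose in addition that the triples are $r$-close, with $r\le\lambda\rho_0$ small. Theorem~\ref{t:mono} and \eqref{e:close} give
\[
c'\le-\cM_k^T(r/\lambda,w)\le C\|w_{r/\lambda}\|^2\le C\,\frac{r^{2(2+\alpha-k)}}{|\xi-\xi'|^2}.
\]
Therefore
\begin{equation}\label{e:sep}
|\xi-\xi'|\le Cr^{1+\alpha}\ \text{ if }\xi-\xi'\in X_1,\qquad |\xi-\xi'|\le Cr^{\alpha}\ \text{ if }\xi-\xi'\in X_2 .
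\end{equation}

\emph{Step 4: counting.} Fix a translate of $X_2$. By \eqref{e:sep} and Fubini's theorem, the parameters in it that come from $\mathcal N$ and from one of the sets of Step~1 have $2n$-dimensional measure at most $Cr^{2(1+\alpha)+(2n-2)\alpha}$. Summing over these sets gives
\[
Cr^{-n-n\alpha}\,r^{2+2n\alpha}=Cr^{2-n+n\alpha},
\]
which tends to $0$ with $r$ because $\alpha>1-2/n$.
\end{proof}

\subsection{The lower strata}
Let $\delta>0$ be small, depending only on $n$ and the ellipticity of $A$. Let $\mathcal G_m$ be the compact set of pairs $(\xi,x)$ with $\dist(x,\de\Omega)\ge2/m$ such that, for some subspace $Z$ of codimension two,
\[
\tfrac1m\big(\dist(y,Z)^2-\delta^2|y|^2\big)\le u_\xi(x+y)\le m|y|^2\quad\text{for }|y|\le1/m .
\]

\begin{proposition}\label{p:low}
Every $(\xi^0,x^0)\in\mathcal G_m$ with $\xi^0$ good has a compact neighbourhood $\mathcal N$ in $\mathcal G_m$ whose projection to $\Xi$ is null.
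\end{proposition}

\begin{proof}
Use the coordinates $y\mapsto x+\lambda A^{1/2}(x)y$, with $\lambda$ so small that $|A-I|\le\delta$ on $B_2$. In $B_2$, the coincidence set then lies in a cone $\{\dist(y,Z)\le C\delta|y|\}$, with $Z$ of codimension two.

Consider first $(\xi^0,x^0)$, with coincidence set $\Lambda$. Since $Z$ has zero capacity, there is a Lipschitz function $\chi$ that vanishes near $\Lambda\cap\overline B_2$ and satisfies $\|1-\chi\|_{H^1(B_2)}\to0$ as $\delta\to0$. For $\ell$ affine, let $w^\ell$ be the $\Lambda$-harmonic function with $w^\ell-\chi\ell\in H^1_0(B_2\setminus\Lambda)$. The energy identity used in Step~2 above gives $\|w^\ell-\ell\|\le\frac14\|\ell\|$ in $L^2(B_1)$, if $\delta$ is small.

We can thus apply Lemma~\ref{l:cone} repeatedly to $w^\ell$, down to a dyadic radius $\rho_0<1$ at which Lemma~\ref{l:runge} applies. This yields a space $X$ of dimension $n+1$ such that $v=(J\xi)(\rho_0\,\cdot)$ satisfies $\|v-\Pi v\|<\|\Pi v\|$ for $0\ne\xi\in X$. By Lemma~\ref{l:diff}, for two pairs in a small neighbourhood $\mathcal N$ with $0\ne\xi-\xi'\in X$, the same inequality holds for $w=(u_\xi-u_{\xi'})/|\xi-\xi'|$ in the coordinates of $x$, and $\|\Pi(w(\rho_0\,\cdot))\|\ge c$.

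If the two base points are at distance at most $r$, Lemma~\ref{l:cone} applies to $w(\rho\,\cdot)$ for all dyadic $\rho$ between $Cr$ and $\rho_0$. At the smallest such radius we find
\[
c\,r^{1+\epsilon_n}\le\|w(\rho\,\cdot)\|_{L^2(B_1)}\le Cr^2/|\xi-\xi'| .
\]
Cover $\Omega$ with $Cr^{-n}$ balls of diameter $r$. In a translate of $X$, the projection of $\mathcal N$ then has measure at most $Cr^{(n+1)(1-\epsilon_n)-n}$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:generic}]
Let $x\in\Sing(u_\xi)$. If the blow-up at $x$ has rank one, then $(\xi,x,e)\in\mathcal F_m$ for some $e$ and $m$, by Proposition~\ref{p:expansion}. Otherwise $(\xi,x)\in\mathcal G_m$ for some $m$, by Theorem~\ref{t:FGS}(b). The points of $\mathcal F_m$ and $\mathcal G_m$ with $\xi$ good are covered by countably many of the neighbourhoods given by Propositions~\ref{p:top} and~\ref{p:low}. The parameters that are not good form a null set.
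\end{proof}

\section{Stable singular points}\label{s:stable}

We now assume $\alpha<1-2/n$, that is,
\begin{equation}\label{e:count}
1+n\alpha<n-1 .
\end{equation}
After a translation and a dilation, $B_2\subset\Omega$.

\begin{theorem}\label{t:stable}
Let $A\equiv I$. There are positive data $(f_0,g_0)$, and a neighbourhood of them in $C^{0,\alpha}(\overline\Omega)\times C^0(\de\Omega)$, such that every solution with data in this neighbourhood has a singular point.
\end{theorem}

We shall locate the singular point by an infinite sequence of choices, which depend on the solution. The constants are fixed in the order $\theta,\sigma,\eta,K,\tau,\eps$. We write $C_K$ for constants that may depend on $K$ and on the constants preceding it.

\subsection{A self-similar profile}
For an affine function $\ell$ on $\R^{n-1}$, put $|\ell|=|\ell(0)|+|\nabla\ell|$.

\begin{lemma}\label{l:cover}
For all small $\theta$ there are points $c_1,\dots,c_N\in B'_{1/8}$ at mutual distance at least $5\theta$, and affine functions $\ell_1,\dots,\ell_N$, with the following property. Set $S_j(y')=c_j+\theta y'$. For every affine $\ell$ with $|\ell|\le1$ there is $j$ such that
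\[
\big|\theta^{-1-\alpha}(\ell-\ell_j)\circ S_j\big|\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
A cube in $B'_{1/8}$ contains at least $c\,\theta^{1-n}$ points of $5\theta\mathbb Z^{n-1}$. List them so that consecutive points are at distance $5\theta$. Take a $(\theta^\alpha/50)$-net of the closed unit ball of $\R^{n-1}$ with at most $C\theta^{-(n-1)\alpha}$ elements. To each element $a$ assign a block of $C\theta^{-1-\alpha}$ consecutive points. By \eqref{e:count}, the blocks can be taken disjoint. Along the block of $a$, put $\ell_j(y')=t_j+a\cdot y'$, where $t_j$ increases from $-2$ to $2$ in steps of at most $\theta^{1+\alpha}/10$.

Given $\ell$, choose $a$ with $|\nabla\ell-a|\le\theta^\alpha/50$. Along its block, $(\ell-\ell_j)(c_j)$ changes sign, and moves by at most $\theta^{1+\alpha}/5$ at each step. So for some $j$ its modulus is at most $\theta^{1+\alpha}/5$, and this $j$ works.
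\end{proof}

For a word $\omega=j_1\dots j_k$, put $S_\omega=S_{j_1}\circ\dots\circ S_{j_k}$ and $c_\omega=S_\omega(0)$; the empty word is allowed. For $h\in C_c^\infty(B_2')$ define
\[
\mathcal Sh=\sum_{k\ge0}\theta^{k(1+\alpha)}\sum_{|\omega|=k}h\circ S_\omega^{-1}.
\]
The terms of generation $k$ have disjoint supports, and their derivatives of order $i$ are $O(\theta^{k(1+\alpha-i)})$. Since $0<\alpha<1$, it follows that $\mathcal Sh\in C^{1,\alpha}_c(B_2')$.

Choose $h_0\in C_c^\infty(B'_{1/2})$ equal to $-\ell_j$ on each $S_j(\overline{B_1'})$. Choose $0\le h_1\in C_c^\infty(B_2')$ that vanishes on these balls and is positive on the rest of $\overline{B_1'}$. Put
\[
W=\mathcal Sh_1,\qquad\Theta=\mathcal Sh_0+KW .
\]
Then $W\ge0$, and $W>0$ on $B_1'$ outside a Cantor set, which is null because $N\theta^{n-1}<1$. Moreover
\begin{equation}\label{e:selfsim}
\Theta\circ S_j=\theta^{1+\alpha}\Theta-\ell_j\circ S_j\quad\text{on }B_1' .
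\end{equation}
With $C$ independent of $K$, we also have
\begin{equation}\label{e:well}
\Theta\ge KW-C,\qquad\|\Theta^-\|_{L^2(H)}\to0\quad\text{as }K\to\infty .
\end{equation}
The function $\Theta$ plays the role of the thickness of the coincidence set. The term $KW$ confines the places where this thickness would be negative to a set of small measure.

Let $\widehat\Theta(x',s)$ be the Poisson extension of $\Theta$, and set
\[
\varphi(x')=-\de_s\widehat\Theta(x',0),\qquad V(x)=-\int_0^{|x_n|}\widehat\Theta(x',s)\,ds .
\]
Then $\varphi\in C^{0,\alpha}(\R^{n-1})$, $|V|\le\|\Theta\|_\infty|x_n|$, and
\begin{equation}\label{e:V}
\Delta V=\varphi(x')-2\Theta\,\cH^{n-1}|_H .
\end{equation}
By Schauder theory, $V$ is locally $C^{2,\alpha}$ in each closed half-space.

For $|\omega|=k$, $r=\theta^k$ and $|\ell|\le1$, define
\begin{align*}
\varphi_\omega(y')&=r^{-\alpha}\big(\varphi(S_\omega y')-\varphi(c_\omega)\big),\\
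V_{\omega,\ell}(y)&=r^{-2-\alpha}\Big(V(S_\omega y',ry_n)-\tfrac12\varphi(c_\omega)r^2y_n^2\Big)+|y_n|\,m(y').
\end{align*}
Here $m$ is the affine function for which $-\de_nV_{\omega,\ell}(\cdot,0^+)=\Theta+\ell$ on $B_1'$; it exists by \eqref{e:selfsim}. In $B_1$ we have
\[
\Delta V_{\omega,\ell}=\varphi_\omega-2(\Theta+\ell)\,\cH^{n-1}|_H .
\]
On $\{y_n\ge0\}\cap B_2$, the $\alpha$-H\"older seminorm of $D^2V_{\omega,\ell}$ is at most $C_K$. The $2$-jet at the origin is also bounded, since it is determined by the Cauchy data and by $\varphi_\omega(0)=0$. Hence, uniformly in $\omega$ and $\ell$,
\begin{equation}\label{e:Vbound}
|\varphi_\omega|+|\nabla V_{\omega,\ell}|\le C_K\ \text{ in }B_2,\qquad V_{\omega,\ell}=0\ \text{ on }H .
\end{equation}

\subsection{Linearization}

\begin{lemma}\label{l:lin}
Let $\sigma,\eta\in(0,1)$. For every large $K$ there is $\tau>0$ with the following property. Let $U\ge0$ solve $\dv(A\nabla U)=F\chi_{\{U>0\}}$ in $B_1$, where $A$ is constant and symmetric, $F=\lambda+\eps(\varphi_\omega+\tilde\varphi)$, $\eps>0$, and
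\[
|A-I|+|\lambda-1|+\eps+\|\tilde\varphi\|_\infty\le\tau .
\]
Put $P=\lambda y_n^2/(2A_{nn})$, and suppose that, for some $|\ell|\le1$,
\[
z:=\frac{U-P-\eps V_{\omega,\ell}}{\sigma\eps}\qquad\text{satisfies}\qquad\|z\|_{L^2(B_1)}\le1 .
\]
Then there is $z_0\in H^1(B_{1/2})$, harmonic off $H$ and zero on $H$, with $\|z_0\|_{L^2(B_{1/2})}\le1$ and $\|z-z_0\|_{L^2(B_{1/2})}\le\eta$.
\end{lemma}

\begin{proof}
Put $v=(U-P)/\eps$ and $\nu=\eps^{-1}F\chi_{\{U=0\}}\ge0$. Then $\dv(A\nabla v)=\varphi_\omega+\tilde\varphi-\nu$, and $v\le0$ on $\{U=0\}$. So $\dv(A\nabla|v|)\ge-C_K$, and therefore
\[
\sup_{B_{3/4}}|v|+\int_{B_{3/4}}\nu\le C_K .
\]
On $\{U=0\}\cap B_{3/4}$ we have $P=-\eps v$, so that $|y_n|\le C_K\sqrt\tau$. By \eqref{e:Vbound}, also $\sigma z\le|V_{\omega,\ell}|\le C_K\sqrt\tau$ on this set.

The equation for $z$ is
\begin{equation}\label{e:z}
\sigma\dv(A\nabla z)=2(\Theta+\ell)\,\cH^{n-1}|_H-\nu+\tilde\varphi-\dv\big((A-I)\nabla V_{\omega,\ell}\big).
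\end{equation}
Test it with $z\zeta^2$, where $\zeta\in C_c^\infty(B_{3/4})$ equals $1$ on $B_{1/2}$. This gives
\[
\sigma\int A\nabla z\cdot\nabla(z\zeta^2)+2\int_H(\Theta+\ell)\,z\zeta^2\le C_K\sqrt\tau\,\big(1+\|\nabla(z\zeta)\|_{L^2}\big).
\]
On $H$ we have $z=U/(\sigma\eps)\ge0$. If $C_K\sqrt\tau\le1$, then \eqref{e:well} and the trace inequality yield
\[
\int|\nabla(z\zeta)|^2+K\int_HWz\zeta^2\le C,
\]
with $C$ independent of $K$.

Now take counterexamples with $K\to\infty$ and $C_K\sqrt\tau\to0$. A subsequence of the functions $z$ converges weakly in $H^1(B_{1/2})$, and strongly in $L^2$, to some $z_0$. Since $W>0$ almost everywhere on $B_1'$, the trace of $z_0$ on $H$ vanishes. The supports of $\nu$ shrink to $H$, so \eqref{e:z} shows that $z_0$ is harmonic off $H$. This is a contradiction.
\end{proof}

By odd reflection, $z_0$ extends harmonically from either side of $H$. So for each $j$ there are affine functions $\ell^o,\ell^e$ of $y'$ such that, with a dimensional constant $C_0$,
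\begin{equation}\label{e:taylor}
|\ell^o|+|\ell^e|\le C_0,\qquad\big\|z-y_n\ell^o-|y_n|\ell^e\big\|_{L^2(B_{2\theta}(c_j))}\le C_0\theta^{3+n/2}+\eta .
\end{equation}
We fix $\theta<1/16$ as in Lemma~\ref{l:cover} with $C_0\theta^{1-\alpha}\le\frac14$. We then set $\sigma=\theta^{1+\alpha}/(4C_0)$ and $\eta=\frac14\theta^{2+\alpha+n/2}$.

\subsection{Proof of Theorem~\ref{t:stable}}

\emph{Step 1: the data.} Let
\[
f_0=1+\eps\varphi(x'),\qquad\tilde u=\tfrac12x_n^2+\eps V+\eps^2\|\Theta\|_\infty^2,\qquad g_0=\tilde u|_{\de\Omega}.
\]
The function $\tilde u$ is positive, and so is $f_0$ for small $\eps$. Let $u_0$ be the solution with data $(f_0,g_0)$, and put $\tilde z=(u_0-\tilde u)/\eps\in H^1_0(\Omega)$. On $H$ we have $\tilde z\ge-C_K\eps$. Use $\tilde u$ as a competitor in the variational inequality for $u_0$. By \eqref{e:V},
\[
\int_\Omega|\nabla\tilde z|^2\le-2\int_{H\cap\Omega}\Theta\tilde z\le2\|\Theta^-\|_{L^2(H)}\|\tilde z\|_{L^2(H)}+C_K\eps .
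\]
By \eqref{e:well}, we can fix $K$, large enough also for Lemma~\ref{l:lin}, so that $\|\tilde z\|_{L^2}\le\sigma/2$ for all small $\eps$.

Let $\tau$ be small in terms of $K$, and $\eps$ small in terms of $\tau$. From now on, $u$ is any solution whose data satisfy
\[
\|f-f_0\|_{C^{0,\alpha}}+\|g-g_0\|_\infty<\tau\eps/8 .
\]
By \eqref{e:kato}, $\|u-u_0\|_\infty\le C\tau\eps$.

\emph{Step 2: the inductive statement.} Put $r_k=\theta^k$ and $\eps_k=\eps r_k^\alpha$. We construct words $\omega$ of length $k$, each extending the previous one, together with affine functions $b$ and $\ell$ on $\R^{n-1}$ satisfying $|\nabla b|\le\sum_{i<k}\eps_i$ and $|\ell|\le1$. They define
\[
X(y)=\big(S_\omega y',\,b(S_\omega y')+r_ky_n\big),\quad U=r_k^{-2}u\circ X,\quad P=\frac{f(X(0))\,y_n^2}{2(1+|\nabla b|^2)} .
\]
The claim at level $k$ is that $X(B_1)\subset\Omega$ and
\begin{equation}\label{e:ind}
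\|U-P-\eps_kV_{\omega,\ell}\|_{L^2(B_1)}\le\sigma\eps_k .
\end{equation}
For $k=0$ take $b=\ell=0$. Then $P+\eps V_{\emptyset,0}=\frac12x_n^2+\eps V+O(\tau\eps)$, and \eqref{e:ind} follows from Step~1.

\emph{Step 3: from $k$ to $k+1$.} In the variables $y$, the Laplacian becomes $\dv(A\nabla\,\cdot\,)$ with $A$ constant, $|A-I|\le C|\nabla b|$ and $A_{nn}=1+|\nabla b|^2$. Since $f_0$ does not depend on $x_n$,
\[
f\circ X=\lambda+\eps_k(\varphi_\omega+\tilde\varphi),\qquad\lambda=f(X(0)),\qquad|\tilde\varphi|\le\tau/4\ \text{ in }B_1 .
\]
So Lemma~\ref{l:lin} applies, with $\eps_k$ in place of $\eps$. Choose $j$ for the function $\ell$ by Lemma~\ref{l:cover}, and take $\ell^o,\ell^e$ from \eqref{e:taylor}. The new word is $\omega j$, and the new affine functions are given by
\[
\hat b\circ S_\omega=b\circ S_\omega-r_k\eps_k\sigma\ell^o,\qquad\hat\ell=\theta^{-1-\alpha}(\ell-\ell_j-\sigma\ell^e)\circ S_j .
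\]
By the choice of $\sigma$, we have $|\nabla\hat b-\nabla b|\le\eps_k$ and $|\hat\ell|\le1$. The new variables are
\[
\hat y=\theta^{-1}\big(y'-c_j,\;y_n+\eps_k\sigma\ell^o(y')\big),
\]
and the ball $\{|\hat y|<1\}$ is contained in $B_{2\theta}(c_j)$.

The value of $f$ at $\hat y=0$ is $\lambda+\eps_k\varphi_\omega(c_j)+O(\tau\eps_k)$. Also $|\nabla\hat b|^2=|\nabla b|^2+O(\tau\eps_k)$. Hence the new polynomial $\hat P$ satisfies, on $B_{2\theta}(c_j)$,
\[
\theta^2\hat P(\hat y)=P(y)+\eps_k\Big(\sigma y_n\ell^o+\tfrac12\varphi_\omega(c_j)y_n^2\Big)+O(C_K\tau\eps_k).
\]
By \eqref{e:selfsim} and the definition of $V_{\omega,\ell}$, we have the identity
\[
V_{\omega,\ell}(y)+\sigma|y_n|\ell^e-\tfrac12\varphi_\omega(c_j)y_n^2=\theta^{2+\alpha}\,V_{\omega j,\hat\ell}\Big(\frac{y-c_j}\theta\Big).
\]
By \eqref{e:Vbound}, replacing the last argument with $\hat y$ costs at most $C_K\tau$. Combining these facts with \eqref{e:taylor}, we find
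\[
\frac{\|\hat U-\hat P-\eps_{k+1}V_{\omega j,\hat\ell}\|_{L^2(B_1)}}{\eps_{k+1}}\le\sigma\theta^{-2-\alpha-\frac n2}\big(C_0\theta^{3+\frac n2}+\eta\big)+C_K\tau\le\frac\sigma2+C_K\tau .
\]
For small $\tau$ this is at most $\sigma$, which proves \eqref{e:ind} at level $k+1$.

\emph{Step 4: the singular point.} The sets $X(B_1)$ are nested and shrink to a point $x_*$. At level $k$, the point $X^{-1}(x_*)$ lies in $B_{1/4}$ and has last coordinate $O(\eps_k)$. The slopes $\nabla b$ converge, and $f(X(0))\to f(x_*)$. Hence \eqref{e:ind} gives
\[
r_k^{-2}u(x_*+r_k\,\cdot)\to\tfrac12(e\cdot x)^2\quad\text{in }L^2(B_{1/4}),\qquad|e|^2=f(x_*)>0 .
\]
It follows that $u(x_*)=0$, and that $u$ does not vanish identically near $x_*$. So $x_*$ is a free boundary point, and by Theorem~\ref{t:FGS}(b) it is singular. \qed

\end{document}
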